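\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathsf g}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\quad}

\title[Oscillation theorem for fractional Schr\"odinger operators]
{Sturm's oscillation theorem for fractional Schr\"odinger operators
with radial monotone potentials}
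\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be nondecreasing and bounded below. We prove that, for every
$d\ge1$ and $0<\alpha<2$, the $n$-th radial eigenfunction of
$(-\Delta)^{\alpha/2}+V(|x|)$ on $\R^d$ has exactly $n-1$ zeros in the
radial variable, all of them simple. The count of sign changes was known
for $n=2$ by Frank--Lenzmann--Silvestre \cite{FLS}, and for all $n$ on an
interval without potential by Zhang \cite{Zhang}. No regularity of $V$ is
needed, and $V$ may be infinite outside a ball. The theorem also holds for
relativistic kinetic energies and in every angular momentum sector. The main
ingredient is an oscillation theorem for planar resistor networks.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge1$, $0<\alpha<2$ and $m\ge0$, and put
\[
 \cA=(m^2-\Delta)^{\alpha/2}-m^\alpha\qquad\text{on }\R^d.
\]
For $m=0$ this is the fractional Laplacian. Let
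$V:[0,\infty)\to(-\infty,\infty]$ be nondecreasing, and write
\[
 R_V=\sup\{r:V(r)<\infty\},\qquad V_\infty=\lim_{r\to\infty}V(r).
\]
We assume $R_V>0$ and define $H=\cA+V(|x|)$ as a form sum. If
$R_V<\infty$, then $H$ acts in the ball of radius $R_V$ with zero exterior
condition. The spectrum below $V_\infty$ is discrete. We list the radial
eigenvalues there with multiplicity,
\begin{equation}\label{eq:eigensystem}
 H\varphi_n=\lambda_n\varphi_n,\qquad
 \lambda_1\le\lambda_2\le\cdots<V_\infty,
\end{equation}
where the $\varphi_n$ are real, radial and orthonormal.

For $-\Delta+V$, Sturm's theorem says that $\varphi_n$ has $n-1$ zeros. Its
proof rests on the initial value problem for the radial equation, which has
no counterpart for $\cA$. The usual substitute is Courant's theorem for the
harmonic extension to a half-space \cite{BK,FL,FLS,KM}. A nodal line of the
extension may have both ends on the boundary, so this method loses a factor
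of two. For example, on an interval with $\alpha=1$,
Ba\~nuelos--Kulczycki \cite{BK} obtained the bound $2n-2$.

The sharp count for the second eigenfunction is a central step in the
uniqueness theory of nonlinear ground states. It is due to Frank--Lenzmann
\cite{FL} for $d=1$, and to Frank--Lenzmann--Silvestre \cite{FLS} for all $d$
and nondecreasing, sufficiently H\"older continuous $V$. For these
potentials, \cite{FLS} also shows that $\varphi_n(0)\ne0$, so that radial
eigenvalues are simple. The second radial eigenfunction was treated in a ball
by Fall--Weth \cite{FW}, and for $\alpha=1$, $m>0$ by Lv \cite{Lv}. On the
other hand, Andrews--Chen \cite{AC} showed that Sturm's theorem fails for
general potentials on an interval.

Zhang \cite{Zhang} recently proved the sharp count for every eigenfunction of
the fractional Laplacian on an interval. He writes the eigenfunction as a
trigonometric function minus a correction of known sign, which requires the
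potential to be constant. Theorem \ref{thm:main} below gives the sharp count
for every $n$, in every dimension, and for the whole class of nondecreasing
potentials that are bounded below.

\subsection{Main results}
We identify radial functions with their profiles. A zero is \emph{simple} if
the profile is differentiable there with nonzero derivative.

\begin{theorem}\label{thm:main}
The eigenvalues in \eqref{eq:eigensystem} are distinct. Each $\varphi_n$ is
continuous on $[0,R_V)$, satisfies $\varphi_n(0)\ne0$, and
\[
 \#\{r\in(0,R_V):\varphi_n(r)=0\}=n-1.
\]
All these zeros are simple.
\end{theorem}

For $d\ge2$, it follows that $\varphi_n$ has exactly $n$ nodal domains. The
next statement is an immediate consequence of the maximum principle for
$-\Delta+V$. This argument is unavailable for $H$, since the tail of
$\varphi_n$ interacts with all of its nodal domains.

\begin{theorem}\label{thm:forbidden}
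Let $r_n=\sup\{r:V(r)\le\lambda_n\}$ be the classical turning point. Then
$\varphi_n$ has no zero in $(r_n,R_V)$.
\end{theorem}

\begin{corollary}\label{cor:sectors}
Let $Y\ne0$ be a homogeneous harmonic polynomial on $\R^d$. Theorems
\ref{thm:main} and \ref{thm:forbidden} hold for the restriction of $H$ to
functions $Y(x)f(|x|)$, with $f$ as the profile. For $d=1$ this covers both
the even and the odd eigenfunctions.
\end{corollary}

\subsection{Organization}
Section \ref{sec:green} collects estimates for radial Green functions.
Section \ref{sec:hopf} proves a Hopf-type lemma on annuli. Section
\ref{sec:networks}, which can be read independently, contains the oscillation
theorem for networks. Section \ref{sec:approx} transfers it to $H$, and
Section \ref{sec:zeros} proves the main results.

\subsection{Notation}
We write $\mu(dr)=r^{d-1}dr$. For a kernel $P$, a function $f$ and a measure
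$\nu$, we set
\[
 Pf(r)=\int P(r,z)f(z)\,\mu(dz),\qquad P\nu(r)=\int P(r,z)\,\nu(dz).
\]
The number of sign changes $\cS(v,\Sigma)$ is the supremum of all $k$ for
which there are $x_0<\dots<x_k$ in $\Sigma$ with $v(x_{j-1})v(x_j)<0$. The
number of negative eigenvalues of a symmetric matrix $L$ is $\ind L$.
Constants $C$ may depend on $H$ and on the parameters $E,c,R$ fixed in Section
\ref{sec:green}.

\subsection{Proof outline}
We write the eigenvalue equation on a large ball as $(\cA+c)u=wu$, with
$w\ge0$ nonincreasing. We first keep $w$ only on an annulus $a<r<b$, allow a
source on the outer sphere, and show that a nontrivial solution cannot vanish
on the inner sphere (Proposition \ref{prop:hopf}). This is where monotonicity
is essential. As in the monotonicity formulas of \cite{CS,FLS}, we multiply by
the radial derivative. We integrate, however, only up to the maximum point of
a weighted primitive, which gives the nonlocal cross term a sign.

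We then pass from zeros at an endpoint to interior zeros. The operator
$\cA+c$ is a limit of boundary responses of planar resistor networks. This is
a discrete form of the extension in \cite{KM}. For a network, the endpoint
statement says that certain minors are positive. We show that this positivity
survives when the network is cut back from the outside (Proposition
\ref{prop:basin}). The discrete Wronskian is a positive combination of
products of the resulting minors, and Sturm's argument applies. The use of
planarity to determine signs of minors comes from \cite{CIM,Fomin,KW}. In our
setting the forest expansions have weights of both signs, so an additional
induction is required.

The endpoint statement is stable under small perturbations of $w$, including
nonmonotone ones. A multiple zero could be perturbed into additional sign
changes, so all zeros are simple.

\subsection{Further discussion}
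Our results concern one symmetry sector at a time, and we make no claim about
the order of eigenvalues from different sectors. On the interval without
potential, even and odd eigenvalues alternate \cite[Lemma~6.1]{Zhang}, and
Corollary \ref{cor:sectors} then gives the count in \cite[Theorem~1.3]{Zhang}.
We do not treat potentials that are unbounded below, such as the Coulomb
potential. We also do not know whether the zeros of $\varphi_n$ and
$\varphi_{n+1}$ always interlace.

\section{Radial Green functions}\label{sec:green}

This section rewrites the eigenvalue problem as an integral equation on a
ball and establishes the properties of its kernel.

Fix a radial eigenvalue $E<V_\infty$ and a real radial eigenfunction $u$.
Call $(c,R)\in(0,\infty)^2$ \emph{admissible} if $V\le E+c$ on $(0,R)$ and
$V\ge E+c$ on $(R,\infty)$. If $R<R_V$ and $V(R)>E$, then $(V(R)-E,R)$ is
admissible. If there is no such $R$, then $R_V<\infty$ and $(1,R_V)$ is
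admissible. Hence the intervals $[0,R)$ with $R$ admissible cover $[0,R_V)$.
We fix an admissible pair and put
\[
 w=(E+c-V)\one_{(0,R)},\qquad V_*=(V-E-c)\one_{(R,\infty)},
\]
\[
 G=(\cA+c)^{-1},\qquad G^*=(\cA+c+V_*)^{-1}.
\]
Then $w$ is bounded, nonnegative and nonincreasing, $V_*\ge0$, and
\begin{equation}\label{eq:integral}
 u=G^*(wu).
\end{equation}

The symbol of $\cA+c$ is a complete Bernstein function of $|\xi|^2$, so its
reciprocal is a Stieltjes function \cite[Theorem~7.3]{SSV}. Thus there is a
positive measure $\sigma$ on $(0,\infty)$ with
\begin{equation}\label{eq:stieltjes}
 G=\int(t^2-\Delta)^{-1}\sigma(dt),\qquad \int t^{-2}\sigma(dt)=\frac1c.
\end{equation}
By Stieltjes inversion, the density of $\sigma$ on $(m,\infty)$ is
\[
 \frac{2t}{\pi}\,
 \frac{\theta\sin(\pi\alpha/2)}{|\theta e^{i\pi\alpha/2}-m^\alpha+c|^2},
 \qquad \theta=(t^2-m^2)^{\alpha/2}.
\]
It is positive, and comparable to $t^{1-\alpha}$ for large $t$.

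Let $\g_t(x)=t^{d-2}\g_1(tx)$ be the convolution kernel of
$(t^2-\Delta)^{-1}$, and let $\g=\int\g_t\,\sigma(dt)$. These functions are
positive and radially decreasing. Scaling and \eqref{eq:stieltjes} give
\begin{equation}\label{eq:far}
 |\nabla^j\g(x)|\le C_j|x|^{-d-j},\qquad j\ge0.
\end{equation}
On radial functions, $G$ has the kernel
\begin{equation}\label{eq:radial}
 G(r,z)=\int_{S^{d-1}}\g(re_1-zy)\,dy
 =\int i_t(\min\{r,z\})\,k_t(\max\{r,z\})\,\sigma(dt),
\end{equation}
where $i_t(r)=r^{1-d/2}I_{d/2-1}(tr)$ is increasing and
$k_t(r)=r^{1-d/2}K_{d/2-1}(tr)$ is decreasing. In particular, $G(\cdot,z)$
increases on $[0,z]$ and decreases on $[z,\infty)$.

Let $G_T$ be obtained by restricting $\sigma$ to $[1/T,T]$. Its kernel is
continuous on $(0,\infty)^2$, and $0\le G_T\le G$. As $T\to\infty$, we have
$G_T\to G$ locally uniformly off the diagonal of $[0,\infty)^2$, and in
operator norm on $L^2$ and on $L^\infty$. Finally, fix an irrational
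$\beta\in(0,\min\{\alpha,1\})$.

\begin{lemma}\label{lem:kernel}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\g\in L^1\cap L^p$ for some $p>1$. Hence $\|G|\phi_k|\|_\infty\to0$
whenever the $\phi_k$ are uniformly bounded, supported in $[0,R]$, and tend to
zero in measure.
\item If $\phi\ge0$ is supported in $[0,R]$ and $r,b\in[0,R]$, then
\begin{equation}\label{eq:3G}
 \int G(r,z)\phi(z)G(z,b)\,\mu(dz)\le C\|G\phi\|_\infty G(r,b).
\end{equation}
\item For $r$ in a compact subset of $(0,R)$ and $z\in(0,R)$,
\begin{equation}\label{eq:near}
 G(r,z)\le C|r-z|^{\beta-1},\qquad |\partial_rG(r,z)|\le C|r-z|^{\beta-2}.
\end{equation}
Moreover, $\partial_rG(r,z)\to\pm\infty$ as $z\to r\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p$ near $1$, the norm $\|\g_t\|_p=Ct^{-2+d(1-1/p)}$ is
$\sigma$-integrable. This and H\"older's inequality prove (i).

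For (ii), we claim that $\g(x/2)\le C\g(x)$ when $|x|\le2R$. For bounded $t$,
the same inequality holds for $\g_t$ uniformly in $t$. For large $t$, use
$\g_t(x/2)=2^{d-2}\g_{t/2}(x)$ and the behaviour of the density of $\sigma$.
Since one of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$, we obtain the usual
3G inequality
\[
 \g(x-z)\g(z-y)\le C\g(x-y)\bigl(\g(x-z)+\g(z-y)\bigr),\qquad |x|,|y|\le R.
\]
Integrate it against $\phi(|z|)\,dz$ and over the sphere $|y|=b$.

For $z$ near $0$, \eqref{eq:near} follows from \eqref{eq:far}. For the other
$z$, the Bessel asymptotics bound the $j$th $r$-derivative of the last
integrand in \eqref{eq:radial} by $Ct^{j-1}e^{-t|r-z|}$ for $t\ge1$, and
integration gives \eqref{eq:near}. Finally, $i_t'(r)k_t(r)$ and
$-i_t(r)k_t'(r)$ tend to $\frac12r^{1-d}$ as $t\to\infty$, and $\sigma$ has
infinite mass. Monotone convergence gives the last assertion.
\end{proof}

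For $M>R$, put $\kappa_M=\min\{V_*,M\}\one_{(0,M)}$ and
$G^M=(\cA+c+\kappa_M)^{-1}$.

\begin{lemma}\label{lem:killed}
On $[0,R)$, the operator $G^*$ has a symmetric kernel with $0\le G^*\le G$,
and $G^M-G^*\to0$ locally uniformly on $[0,R)^2$. For every finite signed
measure $\nu$ with compact support in $[0,R)$, there is a measure $\nu^*$ on
$[R,\infty)$ such that
\begin{equation}\label{eq:balayage}
 \|\nu^*\|\le\|\nu\|,\qquad G^*\nu=G(\nu-\nu^*)\quad\text{on }[0,R).
\end{equation}
Consequently, Lemma \ref{lem:kernel}\textup{(iii)} also holds for $G^*$.
\end{lemma}

\begin{proof}
The semigroup of $\cA$ preserves positivity, so the kernels $G^M$ lie between
$0$ and $G$ and decrease in $M$. By monotone convergence of forms,
$G^M\to G^*$ strongly. The resolvent identity reads
$G^M\nu=G(\nu-\nu_M)$, where $\nu_M=(\kappa_MG^M\nu)\mu$ is supported in
$[R,\infty)$. For $\nu\ge0$, integration against $\mu$ gives
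$\|\nu_M\|\le\|\nu\|$, and the signed case follows.

Take $\nu=\delta_z$. By \eqref{eq:far}, the $r$-derivatives of
$(G-G^M)(r,z)$ are bounded for $r$ in compact subsets of $[0,R)$, uniformly in
$z$ and $M$. By symmetry, the functions $G-G^M$ are locally equi-Lipschitz on
$[0,R)^2$, so they converge locally uniformly. A vague limit point $\nu^*$ of
$\nu_M$ satisfies \eqref{eq:balayage}. The derivative bounds pass to $G-G^*$,
which proves the last assertion.
\end{proof}

By \eqref{eq:integral}, we have $|u|\le CG|u|$. Repeated use of Young's
inequality shows that $u$ is bounded, and then \eqref{eq:integral} shows that
$u$ is continuous on $[0,R)$.

\begin{lemma}\label{lem:point}
Let $r_0\in(0,R)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $u(r_0)=0$, then $u$ is differentiable at $r_0$.
\item If $|\phi_k(z)|\le C|z-r_0|\one_{(0,R)}(z)$ and $\phi_k\to0$ in measure,
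then
\[
 \sup_{0<r<R}\frac{|G^*\phi_k(r)-G^*\phi_k(r_0)|}{|r-r_0|}\longrightarrow0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|\phi(z)|\le C|z-r_0|^\eta\one_{(0,R)}(z)$, and let $h=|r-r_0|$
be small. Splitting the integral at $|z-r_0|=2h$ and using \eqref{eq:near}
gives
\begin{equation}\label{eq:split}
 |G^*\phi(r)-G^*\phi(r_0)|\le Ch^{\eta+\beta}
 +Ch\int_{|z-r_0|>2h}|z-r_0|^{\beta-2}|\phi(z)|\,dz.
\end{equation}
For (i), take $\phi=wu$. Starting from $\eta=0$, the exponent in the bound
$|u(z)|\le C|z-r_0|^\eta$ improves by $\beta$ as long as $\eta+\beta<1$. Once
$\eta+\beta>1$, the region $|z-r_0|\le2h$ contributes $o(h)$, and the rest of
the difference quotient converges by dominated convergence.

For (ii), take $\eta=1$. By \eqref{eq:split}, the quotient is at most
$Ch_0^\beta+o(1)$ for $h\le h_0$. For $h\ge h_0$ it is at most
$2h_0^{-1}\|G|\phi_k|\|_\infty=o(1)$. Now let $h_0\to0$.
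\end{proof}

The last lemma is a Runge approximation property, proved by the duality
argument of \cite{GSU}.

\begin{lemma}\label{lem:runge}
Let $\Sigma\subset[0,R)$ be compact, and let $J$ be an open interval with
$\overline J\subset(0,R)\setminus\Sigma$. Then the restrictions to $\Sigma$ of
the functions $G^*g$, $g\in C_c^\infty(J)$, are dense in $C(\Sigma)$.
\end{lemma}

\begin{proof}
Suppose that a measure $\nu$ on $\Sigma$ annihilates these functions. By Lemma
\ref{lem:killed}, $G(\nu-\nu^*)=0$ on $J$. Regard $\nu-\nu^*$ as a radial
measure on $\R^d$, and put $v_t=(t^2-\Delta)^{-1}(\nu-\nu^*)$. For $|x|\in J$
we have $\Delta v_t=t^2v_t$ and $|v_t|\le Ct^{-2}e^{-\epsilon t}$ for some
$\epsilon>0$. Applying powers of $\Delta$ gives
\[
 \int t^{2j}v_t(x)\,\sigma(dt)=0,\qquad j\ge0.
\]
The cosine transform of $v_t(x)\sigma(dt)$ is holomorphic in a strip and has
zero Taylor series. Hence $v_t(x)=0$ for all $t>m$. By uniqueness of the
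Laplace transform, $e^{s\Delta}(\nu-\nu^*)(x)=0$ for $s>0$ and $|x|\in J$.
This function is real analytic in $x$, so $\nu=\nu^*$. The two measures have
disjoint supports, and therefore $\nu=0$.
\end{proof}

\section{A Hopf-type lemma on annuli}\label{sec:hopf}

This section shows that a solution on an annulus, driven from the outer
sphere, does not vanish on the inner sphere. We then show that this property
is stable.

For $P=G$ or $P=G_T$, and $0\le a<b\le R$, put
\[
 P_{ab}(r,z)=P(r,z)-P(a,z)-P(r,b)+P(a,b).
\]
Let $\omega\ge0$ be bounded. We call $(P,\omega)$ \emph{transmitting} if, for
all such $a,b$ and all $\tau\in[0,1]$, the equation
\begin{equation}\label{eq:transmission}
 v(r)=\tau\int_a^bP_{ab}(r,z)\,\omega(z)v(z)\,\mu(dz),\qquad a\le r<b,
\end{equation}
has no nonzero solution with $|v|\le CG(\cdot,b)$. Every bounded function
satisfies this growth condition. By \eqref{eq:3G} and $G(a,b)\le G(r,b)$,
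\begin{equation}\label{eq:Pab}
 \int_a^b|P_{ab}(r,z)|\,\phi(z)G(z,b)\,\mu(dz)\le C\|G\phi\|_\infty G(r,b),
 \qquad a\le r<b,
\end{equation}
for $\phi\ge0$, with $C$ independent of $a$, $b$ and $T$.

\begin{proposition}\label{prop:hopf}
The pair $(G,w)$ is transmitting.
\end{proposition}

\begin{proof}
Since $\tau w$ is again nonnegative and nonincreasing, we may take $\tau=1$.
Suppose that $v\ne0$ solves \eqref{eq:transmission}. Put
\[
 f=wv\one_{(a,b)},\qquad s=-\int f\,d\mu,\qquad \nu=f\mu+s\delta_b.
\]
Then $f\ne0$, the measure $\nu$ has total mass zero, and $v=G\nu-G\nu(a)$.
In particular, $v$ is continuous on $[a,b)$ and $v(a)=0$.

\step{Regularity.}
For $0\le\eta\le1$, let $N^\eta$ be the class of $\phi\in L^1(\R^d)$ with
$\|\phi(\cdot+h)-\phi\|_1\le C|h|^\eta$. Since $\int\nabla\g_t=0$, the function
$\phi_t=\g_t*\phi$ then satisfies
\begin{equation}\label{eq:nikolskii}
 \|\nabla\phi_t\|_1\le Ct^{-1-\eta},\qquad
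 \|\phi_t(\cdot+h)-\phi_t\|_1\le C\min\{|h|t^{-1-\eta},|h|^\eta t^{-2}\}.
\end{equation}
Integration against $\sigma$ shows that $G$ maps $N^\eta$ to $N^{\eta+\beta}$
if $\eta+\beta<1$, and to $W^{1,1}$ if $\eta+\beta>1$. In the annulus
$a<|x|<b$, the function $v$ is locally bounded and $w$ has bounded variation.
Thus $wv$ is locally in $N^\eta$ whenever $v$ is. The kernel $\g$ is smooth
away from the origin, so cutoffs and finitely many iterations give
$v\in W^{1,1}_{\rm loc}(a,b)$.

\step{The point at which we cut.}
Let $p=\max\{d-2,0\}$ and
\[
 F(r)=\int_{[0,r)}z^{-p}\,\nu(dz).
\]
This function is continuous on $[0,b]$, vanishes at $0$, and equals $F(b+)$
on $(b,\infty)$. After changing the sign of $v$, we may assume that
$F_*=\max_{[0,b]}F>0$. Since $\nu$ has total mass zero, $F(b+)=0$ if $p=0$,
and $F(b+)=b^{-p}\int_0^bF\,d(z^p)$ if $p>0$. In both cases
\begin{equation}\label{eq:Fmax}
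 F\le F_*\quad\text{on }[0,\infty),\qquad F(b+)<F_*.
\end{equation}
Let $\rho\in(a,b]$ be the smallest point with $F(\rho)=F_*$, and let $\nu_+$
be the restriction of $\nu$ to $[\rho,\infty)$.

We cannot have both $\rho=b$ and $G(b,b)=\infty$. Indeed, in that case $s<0$
by \eqref{eq:Fmax}. Applying \eqref{eq:3G} on a short interval next to $b$
gives $Gf(r)=o(G(r,b))$ as $r\uparrow b$. Hence $v<0$ near $b$, so $F$ is
nonincreasing there, contrary to the choice of $\rho$. It follows that $f$ is
bounded on $(a,\rho)$ and that $G|\nu_+|(\rho)<\infty$.

\step{The cross term.}
By \eqref{eq:radial} and Fubini's theorem,
\[
 X:=\int_a^\rho f\,(G\nu_+)'\,dr
 =\int\Bigl(\int_a^\rho f\,i_t'\,dr\Bigr)
      \Bigl(\int k_t\,d\nu_+\Bigr)\sigma(dt).
\]
The power series of $i_t$ shows that $\psi_t(r)=r^{p+1-d}i_t'(r)$ is
nonnegative and strictly increasing. The function $\chi_t(r)=r^pk_t(r)$
decreases strictly to zero: it is a multiple of $e^{-tr}$ for $d=1$, and equals
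$r^{d/2-1}K_{d/2-1}(tr)$ for $d\ge2$. Integration by parts and \eqref{eq:Fmax}
give
\begin{align*}
 \int_a^\rho f\,i_t'\,dr&=\int_0^\rho\psi_t\,dF
   =\psi_t(0)F_*+\int_0^\rho(F_*-F)\psi_t'\,dr>0,\\
 \int k_t\,d\nu_+&=\int_{[\rho,\infty)}\chi_t\,dF
   =\int_\rho^\infty(F_*-F)\chi_t'\,dr<0.
\end{align*}
Therefore $X<0$.

\step{The contradiction.}
Let $f_\epsilon=f\one_{(a+\epsilon,\rho-\epsilon)}$ and
$h_\epsilon=f\one_{(a,\rho)}-f_\epsilon$. Then
\begin{equation}\label{eq:three}
 \int f_\epsilon v'\,dr=\int f_\epsilon(Gf_\epsilon)'\,dr
 +\int f_\epsilon(Gh_\epsilon)'\,dr+\int f_\epsilon(G\nu_+)'\,dr.
\end{equation}
The function $v_t=(t^2-\Delta)^{-1}f_\epsilon$ satisfies
\[
 \int f_\epsilon v_t'\,dr
 =\int_0^\infty\Bigl(t^2v_t-v_t''-\frac{d-1}{r}v_t'\Bigr)v_t'\,dr
 =-\frac{t^2}{2}v_t(0)^2-(d-1)\int_0^\infty\frac{(v_t')^2}{r}\,dr\le0.
\]
Since $f_\epsilon\in N^1$, \eqref{eq:nikolskii} allows us to integrate this
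against $\sigma$. Hence the first term on the right of \eqref{eq:three} is
nonpositive. For $z$ in the support of $h_\epsilon$, the function $G(\cdot,z)$
is monotone on $(a+\epsilon,\rho-\epsilon)$. The second term is therefore
$O(\|G|h_\epsilon|\|_\infty)=o(1)$. The third term tends to $X<0$.

On the other hand, $w$ is nonnegative and nonincreasing, so the second mean
value theorem gives
\[
 \int f_\epsilon v'\,dr=\frac12\int_{a+\epsilon}^{\rho-\epsilon}w\,(v^2)'\,dr
 \ge-\frac12\|w\|_\infty v(a+\epsilon)^2\longrightarrow0.
\]
This contradicts \eqref{eq:three}.
\end{proof}

\begin{lemma}\label{lem:stable}
There are $\varepsilon_0>0$ and $T_0$ such that $(G_T,\omega)$ is transmitting
whenever
\[
 T\ge T_0,\qquad 0\le\omega\le4\|w\|_\infty,\qquad
 \|\omega-w\|_{L^1(0,R)}<\varepsilon_0.
\]
\end{lemma}

\begin{proof}
Otherwise there are $T_k\to\infty$, uniformly bounded $\omega_k\to w$ in $L^1$,
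and nonzero solutions $v_k$ of \eqref{eq:transmission} with parameters
$(a_k,b_k,\tau_k)\to(a,b,\tau)$. Put
$h_k=\one_{(a_k,b_k)}v_k/G(\cdot,b_k)$ and normalize by $\|h_k\|_\infty=1$.
By \eqref{eq:Pab}, $1\le C\|G|h_k|\|_\infty$. Lemma \ref{lem:kernel}(i) shows
that no subsequence of $h_k$ tends to zero in measure. In particular, $a<b$.

Pass to a subsequence along which $h_k\to h$ weak-$*$ in $L^\infty$, and fix
$r\in(a,b)$. The functions
\[
 z\longmapsto(G_{T_k})_{a_kb_k}(r,z)\,\omega_k(z)\,G(z,b_k)\one_{(a_k,b_k)}(z)
\]
converge in measure. They are uniformly integrable with respect to $\mu$, by
\eqref{eq:Pab} applied to indicator functions. Hence they converge in
$L^1(\mu)$, and
\[
 v_k(r)\longrightarrow
 v(r):=\tau\int_a^bG_{ab}(r,z)\,w(z)G(z,b)h(z)\,\mu(dz).
\]
Thus $h_k\to v/G(\cdot,b)$ pointwise on $(a,b)$. It follows that
$v=G(\cdot,b)h$ almost everywhere and that $v\ne0$. This contradicts
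Proposition \ref{prop:hopf}.
\end{proof}

\section{An oscillation theorem for planar networks}\label{sec:networks}

This section is finite-dimensional. We show that, on a planar grid, the
discrete form of the transmission property implies Sturm's theorem.

\subsection{Minors and forests}
Let $\Gamma$ be a finite rectangular grid in the plane, with a conductance
$\gamma_e>0$ on each edge. We label its bottom vertices from left to right by
consecutive integers. We write $[a,b]$ for the bottom path from $a$ to $b$, and
$(a,b)$ for its inner vertices. The Laplacian of a subgraph $D$ is
\[
 (\cL_DU)(x)=\sum_{xy\in D}\gamma_{xy}\bigl(U(x)-U(y)\bigr).
\]
Let $L=\cL_D+\pi$, where $\pi$ is a real function on the vertices. For vectors
$x_i,y_j$, put
\[
 [x_1,\dots,x_k;y_1,\dots,y_k]
 =\det L\cdot\det\bigl(\langle x_i,L^{-1}y_j\rangle\bigr)_{i,j=1}^k,
\]
where a vertex stands for its coordinate vector. Up to sign this is a bordered
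determinant of $L$. It is therefore a polynomial in the entries of $L$, and is
defined also when $L$ is singular.

For vertices $x,y$, consider the spanning forests of $D$ in which one tree
contains $x$ and $y$, and every other tree has a chosen root at which
$\pi\ne0$. Give such a forest the weight
$\prod_{\rm edges}\gamma_e\prod_{\rm roots}\pi$, and let $Z(xy)$ be the sum of
the weights. Define $Z(xy|x'y')$ in the same way with two distinct unrooted
trees, one containing $x,y$ and the other containing $x',y'$. The all minors
matrix tree theorem \cite{Chaiken} states that
\begin{equation}\label{eq:tree}
 [x;y]=Z(xy),\qquad [x,x';y,y']=Z(xy|x'y')-Z(xy'|x'y).
\end{equation}

Planarity enters through the following \emph{crossing property}. If
$x,y,x',y'$ occur in this cyclic order on the boundary walk of the unbounded
face of a connected plane graph, then every path from $x$ to $x'$ meets every
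path from $y$ to $y'$.

A \emph{basin over $[a,b]$} is a connected subgraph of $\Gamma$ that contains
$[a,b]$ and whose bounded faces are all squares of the grid. Given a function
$q\ge0$ on the bottom vertices, define
\[
 T_D(a,b)=Z(ab)\qquad\text{for }L=\cL_D-q\one_{(a,b)}.
\]

\begin{lemma}\label{lem:inner}
Let $D$ be a basin over $[a,b]$. Consider a spanning forest of $D$ with a tree
through $a$ and $b$. Suppose that the other trees are divided into
\emph{inner} trees, each containing a vertex of $(a,b)$, and \emph{outer}
trees, each containing a boundary vertex of $\Gamma$ outside $[a,b]$. Let $X$
be the set of vertices that lie in no outer tree. Then the induced subgraph
$D[X]$ is a basin over $[a,b]$.
\end{lemma}

\begin{proof}
By the crossing property in $\Gamma$, no outer tree meets $[a,b]$. Thus $D[X]$
contains $[a,b]$. It is connected because every tree in $X$ meets $[a,b]$. A
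cycle in $D[X]$ cannot enclose a vertex of an outer tree, since this tree
reaches the boundary of $\Gamma$ without meeting the cycle. Hence every
bounded face of $D[X]$ is a face of $D$.
\end{proof}

We use the lemma as follows. In a forest sum, let the inner trees be those
rooted in $(a,b)$, where $\pi=-q$. If we fix the outer trees and sum over
everything else, we obtain the factor $T_{D[X]}(a,b)$.

\subsection{Cutting back the network}

\begin{proposition}\label{prop:basin}
Suppose that $T_\Gamma(a,b)>0$ whenever $a_0\le a<b\le b_0$. Then
$T_D(a,b)>0$ whenever $a_0\le a\le b\le b_0$ and $D$ is a basin over $[a,b]$.
\end{proposition}

\begin{proof}
We use induction on $b-a$. If $b-a\le1$, then $T_D(a,b)$ is a weighted count of
spanning trees and is positive. Let $b-a\ge2$, and put $a'=a+1$ and $b'=b-1$.

The boundary walk of a basin runs along the lower side of $[a,b]$ and then
returns from $b$ to $a$. Suppose that the returning part of the walk of $D$
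visits a vertex $j\in(a,b)$. Then $j$ separates $a$ from $b$, and $D$ is the
union of basins $D_1$ over $[a,j]$ and $D_2$ over $[j,b]$ that share only $j$.
In this case $T_D(a,b)=T_{D_1}(a,j)T_{D_2}(j,b)>0$. We may therefore assume
that
\begin{equation}\label{eq:detour}
 D\text{ contains a path from $a$ to $b$ that avoids }(a,b).
\end{equation}

\step{Reduction to one edge.}
Let $D'\supset D$ be a basin. Suppose that some square of $D'$ is not a face of
$D$. It then lies in the unbounded face of $D$, so it can be joined to infinity
by a curve that avoids $D$ and all vertices. This curve leaves the bounded
faces of $D'$ for the last time across an edge $e\notin D$. The edge $e$
separates a square of $D'$ from the unbounded face, so $D'-e$ is again a basin
containing $D$.

Starting from $\Gamma$ and repeating this step, we reach a basin with the same
bounded faces as $D$. It consists of $D$ and pendant trees that avoid $(a,b)$
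except at their points of attachment. These trees multiply $T_D(a,b)$ by the
product of their conductances. It thus suffices to show that $T_{D'}(a,b)>0$
implies $T_{D'-e}(a,b)>0$.

\step{An identity.}
Let the returning walk of $D'$ traverse $e$ from $x$ to $x'$, and put
$\xi=\delta_x-\delta_{x'}$. Brackets refer to $L=\cL_{D'}-q\one_{(a,b)}$.
Brackets with the subscript $e$ refer to $L-\gamma_e\,\xi\otimes\xi$, which is
the corresponding matrix for $D'-e$. The formula for a rank-one perturbation
gives, for any two lists $P,Q$ of the same length,
\[
 [P;Q]_e=[P;Q]-\gamma_e[P,\xi;Q,\xi].
\]
Sylvester's determinant identity gives
\[
 [a;b]\,[a,a',\xi;b,b',\xi]
 =[a,a';b,b']\,[a,\xi;b,\xi]-[a,a';b,\xi]\,[a,\xi;b,b'].
\]
Combining the two formulas, we obtain
\begin{equation}\label{eq:key}
 [a;b]_e\,[a,a';b,b']=[a;b]\,[a,a';b,b']_e
 -\gamma_e\,[a,a';b,\xi]\,[a,\xi;b,b'].
\end{equation}

\step{The signs in \eqref{eq:key}.}
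By \eqref{eq:tree} and the crossing property, $[a,a';b,b']=Z(ab|a'b')$. Apply
Lemma \ref{lem:inner} over $[a',b']$, with the tree through $a$ and $b$ as the
only outer tree. Then $Z(ab|a'b')$ is a sum of terms $T_{D'[X]}(a',b')$ with
positive coefficients, and these terms are positive by induction. The sum is
not empty: by \eqref{eq:detour}, the outer tree can be a spanning tree of the
component of $a$ in $D'-(a,b)$. The same argument applies to $D'-e$. Hence
\begin{equation}\label{eq:sign1}
 [a,a';b,b']>0,\qquad [a,a';b,b']_e>0.
\end{equation}

The vertices $a,b',b,x,x'$ occur in this cyclic order on the boundary walk of
$D'$. Therefore $Z(ab|xb')=Z(ab|x'b')=0$, and
\[
 -[a,\xi;b,b']=Z(ab'|xb)-Z(ab'|x'b).
\]
In a forest counted by $Z(ab'|x'b)$, the tree through $b$ and $x'$ also
contains $x$. Otherwise $x$ would be joined, in another tree, to a vertex
$j\in[a,b']$, which contradicts the crossing property for $j,b,x,x'$. The
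difference is thus the sum over those forests counted by $Z(ab'|xb)$ in which
the tree through $b$ avoids $x'$. Fix this tree and apply Lemma
\ref{lem:inner} over $[a,b']$. By induction, each resulting term is positive.
This proves the first of the inequalities
\begin{equation}\label{eq:sign2}
 [a,\xi;b,b']\le0,\qquad [a,a';b,\xi]\ge0.
\end{equation}
For the second, write $[a,a';b,\xi]=Z(ax'|a'b)-Z(ax|a'b)$ and exchange left and
right.

If $[a;b]>0$, then \eqref{eq:key}, \eqref{eq:sign1} and \eqref{eq:sign2} give
$[a;b]_e>0$, as required.
\end{proof}

\subsection{The discrete theorem}

\begin{theorem}\label{thm:discrete}
Let $p_1<\dots<p_k$ be bottom vertices, and let $q\ge0$ be supported on them.
Let $\kappa\ge0$ be nonzero and supported on boundary vertices of $\Gamma$
outside $[p_1,p_k]$. Assume that, for all $\tau\in[0,1]$ and
$p_1\le a<b\le p_k$,
\begin{equation}\label{eq:hyp}
 T_\Gamma(a,b)\ne0\quad\text{when $q$ is replaced by }\tau q.
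\end{equation}
Put $L=\cL_\Gamma+\kappa-q$. If $LU=0$ and $U(p_k)\ne0$, then
\[
 \cS(U,\{p_1,\dots,p_k\})=\ind L.
\]
\end{theorem}

\begin{proof}
Let $L_\tau=\cL_\Gamma+\kappa-\tau q$, and let $L_\tau^\circ$ be obtained by
deleting the row and column of $p_k$. Both matrices are positive definite at
$\tau=0$. The null vector $U$ of $L$ spans a complement of the hyperplane of
functions vanishing at $p_k$, so $\ind L=\ind L_1^\circ$. This settles the case
$k=1$. For $k\ge2$, define, with brackets referring to $L_\tau$,
\[
 y_i=[p_i;p_k],\qquad W_i=[p_i,p_{i+1};p_1,p_k].
\]

\step{Positivity of the Wronskians $W_i$.}
The quantity in \eqref{eq:hyp} is positive at $\tau=0$, hence for all
$\tau\in[0,1]$. Thus Proposition \ref{prop:basin} applies to $\tau q$. In
$y_1=Z(p_1p_k)$, take as outer trees those rooted in the support of $\kappa$.
They have positive weights, so Lemma \ref{lem:inner} gives $y_1>0$.

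By the crossing property, $W_i=Z(p_1p_i|p_{i+1}p_k)$. Every root lies in
$(p_1,p_i)$, in $(p_{i+1},p_k)$, or in the support of $\kappa$. Apply Lemma
\ref{lem:inner} over $[p_1,p_i]$ and over $[p_{i+1},p_k]$, obtaining disjoint
sets $X$ and $X'$. Group the forests according to $X$, $X'$ and the trees
rooted in the support of $\kappa$. This expresses $W_i$ as a sum of products
\[
 T_{\Gamma[X]}(p_1,p_i)\,T_{\Gamma[X']}(p_{i+1},p_k)
\]
with positive coefficients. Cutting $\Gamma$ along a vertical line shows that
the sum is not empty. Hence $W_i>0$.

\step{Counting sign changes.}
Expanding a $3\times3$ determinant with two equal columns gives
\[
 y_{i-1}W_i-y_i\,[p_{i-1},p_{i+1};p_1,p_k]+y_{i+1}W_{i-1}=0,\qquad 1<i<k.
\]
Since $y_1>0$, no two consecutive $y_i$ vanish. Moreover, $y_i=0$ implies
$y_{i-1}y_{i+1}<0$ for $1<i<k$. As $\tau$ varies, the number of sign changes of
$(y_1,\dots,y_k)$ can therefore change only at a zero $\tau_0$ of
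$y_k=\det L_\tau^\circ$.

At such a zero, let $\iota=\ind L_{\tau_0}^\circ$. The number $W_{k-1}$ is the
$(p_{k-1},p_1)$ entry of $\adj L_{\tau_0}^\circ$, so the kernel of
$L_{\tau_0}^\circ$ is one-dimensional. It is spanned by $Y=[\,\cdot\,;p_k]$.
Hence $\adj L_{\tau_0}^\circ$ is a positive multiple of
$(-1)^\iota\,Y\otimes Y$, and $y_{k-1}$ has the sign $(-1)^\iota$.

The index of $L_\tau^\circ$ is the number of eigenvalues of
$(L_0^\circ)^{-1}q$ that exceed $1/\tau$. It equals $\iota$ just before
$\tau_0$ and $\iota+1$ just after. Thus $y_k$ has the sign of $y_{k-1}$ just
before $\tau_0$ and the opposite sign just after. The index and the number of
sign changes both increase by one.

At $\tau=0$ both numbers are zero, because all $y_i$ are positive by
\eqref{eq:tree}. At $\tau=1$, the adjugate of $L$ is nonzero, so $\ker L$ is
spanned by $Y$. Hence $U$ is a multiple of $Y$ and $y_k\ne0$. This proves the
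theorem.
\end{proof}

\section{Approximation by networks}\label{sec:approx}

This section transfers Theorem \ref{thm:discrete} to the operator $G^*$. We
first realize $G_T$ as a limit of Green matrices of grids.

\begin{lemma}\label{lem:grid}
Fix a large $T$ and a compact interval $Q\subset(0,\infty)$. There is a
sequence of grids $\Gamma$ with the following properties. The bottom vertices
$j$ correspond to the points $x_j=jh$ of an interval containing $Q$ in its
interior, and $h\to0$. There is a nonzero function $\kappa^0\ge0$, supported on
the rightmost column, such that
\begin{align}
 (\cL_\Gamma+\kappa^0)^{-1}(i,j)&=G_T(x_i,x_j)+o(1),\label{eq:grid1}\\
 \langle\delta_i-\delta_a,\cL_\Gamma^{-1}(\delta_j-\delta_b)\rangle
 &=(G_T)_{x_ax_b}(x_i,x_j)+o(1),\label{eq:grid2}
\end{align}
uniformly for $x_i,x_j,x_a,x_b\in Q$.
\end{lemma}

\begin{proof}
First approximate $G_T$ uniformly on $Q^2$ by replacing $\sigma|_{[1/T,T]}$
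with a finite sum $\sum_{l=1}^N\sigma_l\delta_{t_l}$, where $\sigma_l>0$ and
$0<t_1<\dots<t_N$. Put $t_0=0$ and let $\sigma_0>0$. By Stieltjes' continued
fraction theorem \cite[Supplement~II]{GK}, there are a path with vertices
$0,\dots,N$, positive conductances and Laplacian $\cL_2$, and a positive
diagonal matrix $B_2$, such that
\[
 (\zeta B_2+\cL_2)^{-1}(0,0)=\sum_{l=0}^N\frac{\sigma_l}{\zeta+t_l^2},
 \qquad \zeta>0.
\]
Let $\cL_1$ be the Laplacian of the path with vertices $x_j=jh\in[1/S,S]$ and
conductances $x_j^{d-1}/h$. Let $B_1$ be diagonal with entries $hx_j^{d-1}$,
and let $\Pi$ be the projection onto the last vertex. Define
\[
 \cL_\Gamma=\cL_1\otimes B_2+B_1\otimes\cL_2,\qquad \kappa^0=\Pi\otimes B_2.
\]
The first matrix is the Laplacian of a grid with positive conductances.
Diagonalizing $\cL_1+\Pi$ relative to $B_1$ shows that the left side of
\eqref{eq:grid1} is
\[
 \sum_{l=0}^N\sigma_l\,(\cL_1+\Pi+t_l^2B_1)^{-1}(i,j).
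\]
The same formula without $\Pi$ gives $\cL_\Gamma^{-1}$ between bottom vectors
of sum zero.

Fix $t>0$. The matrices $\cL_1+t^2B_1$ and $\cL_1+\Pi+t^2B_1$ are the standard
three-point schemes for $-(r^{d-1}y')'+t^2r^{d-1}y$ on $[1/S,S]$. The boundary
condition is $y'=0$ at $1/S$. At $S$ it is $y'=0$ and $r^{d-1}y'+y=0$,
respectively. As $h\to0$, their inverses converge uniformly to the Green
functions of these regular Sturm--Liouville problems. As $S\to\infty$, the
solutions satisfying the left and right boundary conditions are $i_t+o(1)k_t$
and $k_t+o(1)i_t$. Both Green functions therefore converge uniformly on $Q^2$
to the last integrand in \eqref{eq:radial}.

The terms with $l=0$ are at most $C(S)\sigma_0$, since the total resistance of
the path is bounded in terms of $S$. It remains to choose $S$ large, then
$\sigma_0$ small, and then $h$ small.
\end{proof}

Let $n_-$ and $n_+$ be the numbers of radial eigenvalues of $H$ in
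$(-\infty,E)$ and in $(-\infty,E]$, counted with multiplicity.

\begin{proposition}\label{prop:count}
There is $\varepsilon>0$ with the following property. Let $\Sigma\subset(0,R)$
be compact, and let $f$ be bounded and vanish outside $\Sigma$. Suppose that
$v=G^*f$ has no zero on $\Sigma$, and that $\omega=\one_\Sigma f/v$ satisfies
\begin{equation}\label{eq:close}
 0\le\omega\le3\|w\|_\infty,\qquad \|\omega-w\|_{L^1(0,R)}<\varepsilon.
\end{equation}
Then
\[
 n_-\le\cS(v,\Sigma)=\cS(v,[0,R))\le n_+-1.
\]
\end{proposition}

\begin{proof}
By the Birman--Schwinger principle, the compact operator $w^{1/2}G^*w^{1/2}$ on
$L^2(\mu)$ has
\begin{equation}\label{eq:BS}
 \text{at least $n_-$ eigenvalues in $(1,\infty)$ and at most $n_+$ in
 $[1,\infty)$.}
\end{equation}
This property is stable under small self-adjoint perturbations in operator
norm. Since $\one_{(0,R)}G^*\one_{(0,R)}$ is compact, we can choose
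$\varepsilon<\varepsilon_0$ so that \eqref{eq:close} implies \eqref{eq:BS} for
$\omega^{1/2}G^*\omega^{1/2}$. Here $\varepsilon_0$ is given by Lemma
\ref{lem:stable}.

Let $\Sigma'$ be the union of $\Sigma$ and finitely many points of $(0,R)$ at
which $v\ne0$. It suffices to prove that
$\cS(v,\Sigma)=\cS(v,\Sigma')\in[n_-,n_+-1]$.

\step{A continuous kernel.}
On $L^2$ and on $L^\infty$, the operator $1+G\kappa_M$ has the bounded inverse
$1-G^M\kappa_M$. Hence $G_T^M=(1+G_T\kappa_M)^{-1}G_T$ converges to $G^M$ in
both operator norms as $T\to\infty$. Put
\[
 \widetilde v=G_T^Mf,\qquad \widetilde\omega=\one_\Sigma f/\widetilde v.
\]
By Lemmas \ref{lem:killed} and \ref{lem:stable}, we can fix first $M$ and then
$T$ so large that three things hold: $\widetilde vv>0$ on $\Sigma'$; the
operator $\widetilde\omega^{1/2}G_T^M\widetilde\omega^{1/2}$ satisfies
\eqref{eq:BS}; and $(G_T,\widetilde\omega)$ is transmitting.

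\step{A discrete solution.}
Apply Lemma \ref{lem:grid} with an interval $Q$ that contains
$\Sigma'\cup[R,M]$ in its interior. Let $I_j=[x_j,x_{j+1})$, and put
\[
 \kappa=\kappa^0+\sum_j\Bigl(\int_{I_j}\kappa_M\,d\mu\Bigr)\delta_j,\qquad
 U=(\cL_\Gamma+\kappa)^{-1}\sum_j\Bigl(\int_{I_j}f\,d\mu\Bigr)\delta_j.
\]
Regard matrices indexed by bottom vertices as kernels that are constant on the
sets $I_i\times I_j$. The map
\[
 P\longmapsto P-P\kappa_M^{1/2}
 \bigl(1+\kappa_M^{1/2}P\kappa_M^{1/2}\bigr)^{-1}\kappa_M^{1/2}P
\]
is continuous under uniform convergence of bounded positive semidefinite
kernels. It sends $G_T$ to $G_T^M$, and $(\cL_\Gamma+\kappa^0)^{-1}$ to
$(\cL_\Gamma+\kappa)^{-1}$. By \eqref{eq:grid1}, we conclude that
\begin{equation}\label{eq:uniform}
 (\cL_\Gamma+\kappa)^{-1}(i,j)=G_T^M(x_i,x_j)+o(1),\qquad
 U(j)=\widetilde v(x_j)+o(1),
\end{equation}
uniformly on $Q$. Let $\omega_h=f/U(j)$ on $I_j\cap\Sigma$ and $\omega_h=0$
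elsewhere, and put $q(j)=\int_{I_j}\omega_h\,d\mu$. Then $\omega_h\ge0$ for
small $h$, and $\omega_h\to\widetilde\omega$ uniformly. By construction,
\[
 LU=0,\qquad L=\cL_\Gamma+\kappa-q.
\]

The index of $L$ is the number of eigenvalues of
$q^{1/2}(\cL_\Gamma+\kappa)^{-1}q^{1/2}$ in $(1,\infty)$. This matrix has the
same nonzero eigenvalues as the integral operator
$\omega_h^{1/2}(\cL_\Gamma+\kappa)^{-1}\omega_h^{1/2}$. By \eqref{eq:uniform},
it satisfies \eqref{eq:BS} for small $h$. It also has the eigenvalue $1$.
Therefore
\begin{equation}\label{eq:index}
 n_-\le\ind L\le n_+-1.
\end{equation}

\step{Verification of \eqref{eq:hyp}.}
Let $\mathcal P$ and $\mathcal P'$ be the sets of $j$ for which $I_j$ meets
$\Sigma$ and $\Sigma'$, respectively. Suppose that \eqref{eq:hyp} fails along a
subsequence, for some $\tau$ and some
$\min\mathcal P'\le a<b\le\max\mathcal P'$. Up to sign, $T_\Gamma(a,b)$ is the
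minor obtained by deleting the column of $a$ and the row of $b$. Hence there is
$Y\ne0$ with
\[
 Y(a)=0,\qquad \cL_\Gamma Y=\tau q\one_{(a,b)}Y+s\delta_b
\]
for some $s\in\R$. The entries of the right side have sum zero, so
\[
 Y(i)=\tau\sum_{a<j<b}
 \langle\delta_i-\delta_a,\cL_\Gamma^{-1}(\delta_j-\delta_b)\rangle\,q(j)Y(j).
\]
Normalize by $\max_{(a,b)}|Y|=1$. By \eqref{eq:grid2} and the bound
$q(j)\le Ch$, the length $x_b-x_a$ is bounded below. The kernel $G_T$ is
uniformly continuous on $Q^2$. By the Arzel\`a--Ascoli theorem, a subsequence
of the functions $Y$ therefore converges uniformly to a nonzero bounded solution
of \eqref{eq:transmission} for $(G_T,\widetilde\omega)$. This is impossible.

For small $h$, the support of $\kappa$ lies to the right of $\mathcal P'$, and
$U(j)$ has the sign of $v$ on $I_j\cap\Sigma'$. Theorem \ref{thm:discrete}
applies to both $\mathcal P$ and $\mathcal P'$, and gives
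\[
 \cS(v,\Sigma)=\cS(U,\mathcal P)=\ind L=\cS(U,\mathcal P')=\cS(v,\Sigma').
\]
Together with \eqref{eq:index}, this proves the proposition.
\end{proof}

\section{Zeros of the eigenfunctions}\label{sec:zeros}

We apply Proposition \ref{prop:count} to small perturbations of $u$, after
removing the source $wu$ near the zeros of $u$. The main results then follow.

\subsection{Perturbations of the eigenfunction}
Let $R_w=\sup\{r:w(r)>0\}$, and put
\[
 O=\{r\in(0,R_w):u(r)\ne0\},\qquad \mathcal Z=(0,R_w)\setminus O.
\]
The set $O$ is open, and it is nonempty by \eqref{eq:integral}.

\begin{proposition}\label{prop:zeros}
Every zero of $u$ in $[0,R)$ lies in $(0,R_w)$ and is simple. The number of
these zeros is at least $n_-$ and at most $n_+-1$.
\end{proposition}

\begin{proof}
Let $g$ be bounded and supported in a compact subset of $(0,R_w)$. Assume that
$g\one_O$ vanishes outside a compact subset of $O$. Put
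$\Lambda=2\|G^*g\|_\infty+2$. For $\delta>0$, define
\begin{equation}\label{eq:cut}
 \Sigma_\delta=\{r\in[\delta',R_w-\delta']:|u(r)|\ge\Lambda\delta\},\qquad
 e_\delta=G^*(wu\one_{O\setminus\Sigma_\delta}).
\end{equation}
Here $\delta'\in(0,\delta)$ is so small that the two end intervals contribute
at most $\delta^2$ to $\|e_\delta\|_\infty$. On the rest of
$O\setminus\Sigma_\delta$ we have $|u|<\Lambda\delta$, and the measure of this
set tends to zero. Lemma \ref{lem:kernel}(i) gives
$\|e_\delta\|_\infty=o(\delta)$. Set
\[
 f_\delta=wu\one_{\Sigma_\delta}+\delta g,\qquad
 v_\delta=G^*f_\delta=u+\delta G^*g-e_\delta.
\]
For small $\delta$, we have $|v_\delta-u|\le|u|/2$ on $\Sigma_\delta$.
Moreover, $w$ and $|u|$ are bounded below on compact subsets of $O$. It follows
that, on $O$,
\begin{equation}\label{eq:weights}
 0\le\one_{\Sigma_\delta}f_\delta/v_\delta\le3\|w\|_\infty,\qquad
 \one_{\Sigma_\delta}f_\delta/v_\delta\longrightarrow w\quad\text{pointwise}.
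\end{equation}

\step{The set $\mathcal Z$ has measure zero.}
Suppose not. Choose nonempty compact sets
$\mathcal Z_0<\mathcal Z_1<\dots<\mathcal Z_{n_+}$ in $\mathcal Z$ whose union
$\mathcal Z'$ satisfies
$\int_{\mathcal Z\setminus\mathcal Z'}w\,dr<\varepsilon/2$. Let $\zeta=(-1)^j$
on $\mathcal Z_j$. For any $\eta>0$, Lemma \ref{lem:runge} provides
$g_0\in C_c^\infty(O)$ such that $g=w\zeta\one_{\mathcal Z'}+g_0$ satisfies
$|G^*g-\zeta|<\eta$ on $\mathcal Z'$. On $\mathcal Z'$ we then have
\[
 f_\delta=\delta w\zeta,\qquad |v_\delta-\delta\zeta|\le\delta(\eta+o(1)).
\]
Take $\eta$ small and then $\delta$ small. By \eqref{eq:weights}, Proposition
\ref{prop:count} applies with $\Sigma=\Sigma_\delta\cup\mathcal Z'$. But
$v_\delta$ has $n_+$ sign changes on $\mathcal Z'$, which is a contradiction.

From now on $g\in C_c^\infty(O)$. Since $\mathcal Z$ has measure zero,
Proposition \ref{prop:count} applies with $\Sigma=\Sigma_\delta$ for small
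$\delta$. It gives
\begin{equation}\label{eq:final}
 n_-\le\cS(u,\Sigma_\delta)=\cS(v_\delta,[0,R))\le n_+-1.
\end{equation}

\step{There is no zero in $\{0\}\cup[R_w,R)$.}
Suppose that $r_0$ is such a zero. By Lemma \ref{lem:runge}, we can choose $g$
with $G^*g(r_0)=\pm1$. Then $v_\delta(r_0)=\pm\delta+o(\delta)$. The set
$\Sigma_\delta$ is the same for $g$ and $-g$, and it lies entirely on one side
of $r_0$. For one of the two signs, the point $r_0$ adds a sign change to those
on $\Sigma_\delta$. This contradicts \eqref{eq:final}.

\step{The zeros are simple.}
Let $r_0\in\mathcal Z$. By Lemma \ref{lem:point}(i), $u'(r_0)$ exists. Suppose
that it is zero.

The linear map $g\mapsto\bigl(G^*g(r_0),(G^*g)'(r_0)\bigr)$ from
$C_c^\infty(O)$ to $\R^2$ is onto. Indeed, by Lemmas \ref{lem:kernel}(iii) and
\ref{lem:killed}, nonnegative bumps close to $r_0$ on either side give two
vectors with nonnegative first entries and with second entries of opposite
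signs. By Lemma \ref{lem:runge}, some $g$ gives a nonzero first entry. These
three vectors do not lie on one line through the origin. We can therefore
choose $g_0,g_1\in C_c^\infty(O)$ such that the functions $z_j=G^*g_j$ satisfy
\[
 z_0(r_0)=1,\qquad z_1(r_0)=0,\qquad z_1'(r_0)=1.
\]
In this step only, put $\Lambda=2+2\sup_r|z_1(r)|/|r-r_0|$ and replace
$\Sigma_\delta$ in \eqref{eq:cut} by
\[
 \Sigma_\delta=\{r\in[\delta',R_w-\delta']\setminus\{r_0\}:
 |u(r)|\ge\Lambda\delta|r-r_0|\}.
\]
Since $u'(r_0)=0$, this set is compact and avoids a neighbourhood of $r_0$.
With $\delta'$ sufficiently small, Lemmas \ref{lem:kernel}(i) and
\ref{lem:point}(ii) give
\[
 e_\delta(r_0)=o(\delta),\qquad
 |e_\delta(r)-e_\delta(r_0)|\le o(\delta)|r-r_0|\quad\text{on }(0,R).
\]
Set
$f_\delta=wu\one_{\Sigma_\delta}\pm\delta g_1+e_\delta(r_0)g_0$ and
$v_\delta=G^*f_\delta$. Then
\begin{equation}\label{eq:slope}
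 |v_\delta(r)-u(r)\mp\delta z_1(r)|\le o(\delta)|r-r_0|\quad\text{on }(0,R).
\end{equation}
Hence again $|v_\delta-u|\le|u|/2$ on $\Sigma_\delta$, and \eqref{eq:weights}
and \eqref{eq:final} remain valid.

Fix a small $\delta$. By \eqref{eq:slope}, $v_\delta(r)$ has the sign of
$\pm(r-r_0)$ near $r_0$. Choose the sign so that, just to the left of $r_0$,
the function $v_\delta$ has the sign opposite to that of $u$ at the last point
of $\Sigma_\delta\cap(0,r_0)$. Two points near $r_0$ then add two sign changes
to those on $\Sigma_\delta$. This contradicts \eqref{eq:final}, so
$u'(r_0)\ne0$.

\step{The number of zeros.}
Use \eqref{eq:cut} and \eqref{eq:final} with $g=0$. Every finite subset of $O$
lies in $\Sigma_\delta$ for small $\delta$, so
$n_-\le\cS(u,(0,R_w))\le n_+-1$. Since all zeros are simple, their number
equals the number of sign changes.
\end{proof}

\subsection{Proof of the main results}

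\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:zeros}, no real radial eigenfunction with eigenvalue
$E$ vanishes at the origin. The radial eigenspace is therefore one-dimensional.
For $E=\lambda_n$, this gives $n_-=n_+-1=n-1$. Hence, for every admissible
pair $(c,R)$, the function $\varphi_n$ is continuous on $[0,R)$ and has exactly
$n-1$ zeros there, all simple. These intervals cover $[0,R_V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forbidden}]
For every $R\in(r_n,R_V)$, the pair $(V(R)-\lambda_n,R)$ is admissible. By the
preceding proof, all $n-1$ zeros of $\varphi_n$ lie in $(0,R)$. Let
$R\downarrow r_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sectors}]
Let $Y$ have degree $\ell$. By Bochner's relation
\cite[Chapter~IV, Theorem~3.10]{SW}, the Fourier transform of $Y(x)f(|x|)$ is a
constant multiple of $Y(\xi)$ times the Fourier transform of $f$ as a radial
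function on $\R^{d+2\ell}$. After normalization, the map $Yf\mapsto f$ is thus
a unitary equivalence between the restriction of $H$ and the radial part of
$\cA+V$ in dimension $d+2\ell$. Apply Theorems \ref{thm:main} and
\ref{thm:forbidden} in that dimension.
\end{proof}

\end{document}
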